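# Goodwillie towers with derivatives the spectral Lie operad

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pointed spaces and spectral Lie algebras have the same stabilization and the same operad of Goodwillie derivatives. We prove that at each prime there is no third possibility. The Goodwillie towers of categories with these derivatives are classified by sets of primes, and each is rigid. The main tool is an Artin–Schreier theorem for coalgebras over the sphere spectrum. It also identifies simply connected spaces with Frobenius-fixed coalgebras, with no finiteness hypothesis.

## 1. Introduction

"Category" means ∞-category, and "coalgebra" means non-counital $E_\infty$-coalgebra. Blans and Blom [BB1] made the derivatives $\partial_*\mathrm{id}_{\mathcal C}$ into an operad, and in [BB2] they showed how to compute it. We study the inverse problem: how much of $\mathcal C$ does this operad determine?

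Derivatives see only Heuts's Goodwillie tower $\{\mathcal P_n\mathcal C\}$. The precise problem, posed in [He, Ch. 1], is therefore to classify the towers with given derivatives. We solve it for the derivatives of spaces.

Call a pointed compactly generated category $\mathcal C$ **of Lie type** if there is an equivalence $\mathrm{Sp}(\mathcal C)\simeq\mathrm{Sp}$ under which $\partial_*\mathrm{id}_{\mathcal C}$ is the spectral Lie operad $\mathbb L$.

### Previous results

- Pointed spaces $\mathcal S_*$ and spectral Lie algebras $\mathrm{Lie}$ are of Lie type [Ch; BB2, §5]. Blans and Heuts [BH] transferred many classical theorems from the first category to the second.
- Heuts [He] describes the towers with given derivatives by an infinite sequence of Tate diagonals, each depending on all earlier choices. He deduces uniqueness when Tate constructions vanish, for example rationally. Over the sphere they do not vanish, and to my knowledge the set of solutions has not been determined.
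- Mandell [Ma] and Bachmann–Burklund [BaBu] proved Artin–Schreier theorems for Eilenberg–MacLane spaces over fields.
- Yuan [Yu] embedded simply connected *finite* complexes into Frobenius-fixed $E_\infty$-rings, leaving the integral essential image open. Nikolaus [Ni] constructed the coherent Frobenius action on bounded-below $p$-complete coalgebras.

### New results

**Theorem A.** *For $\mathcal C$ of Lie type, let $\Pi(\mathcal C)$ be the set of primes $p$ for which the counit $P_p(\Sigma^\infty\Omega^\infty)\to\mathrm{id}$ has no section after localization at $p$.*

1. *Two categories $\mathcal C,\mathcal D$ of Lie type have equivalent Goodwillie towers if and only if $\Pi(\mathcal C)=\Pi(\mathcal D)$.*
2. *$\Pi(\mathcal S_*)$ is the set of all primes, $\Pi(\mathrm{Lie})$ is empty, and every set of primes occurs.*
3. *Fix framings (Definition 2.1). The space of framed jets of functors $\mathcal D\to\mathcal C$ (§7) is contractible if $\Pi(\mathcal C)=\Pi(\mathcal D)$, and empty otherwise.*

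Thus the whole tower of $\mathcal S_*$ is characterized by its operad and one nonsplitting condition at each prime.

For a spectrum $Z$, let $\iota:\tau Z\to Z$ be the fibre of $Z\to Z_{\mathbb Q}$. A bounded-below coalgebra has a Frobenius $\varphi:\tau Z\to Z$ (§3).

**Theorem B.** *For a bounded-below coalgebra $Z$ and a connected spectrum $W$, there are natural equivalences*
$$\mathrm{Map}_{\mathrm{coAlg}}(Z,\Sigma^\infty\Omega^\infty W)\simeq\mathrm{Map}_{\mathrm{Sp}}(\mathrm{cofib}(\varphi-\iota),W),$$
$$\mathrm{Map}_{\mathrm{coAlg}}\Big(Z,\bigoplus_{n\ge1}(W^{\otimes n})_{h\Sigma_n}\Big)\simeq\mathrm{Map}_{\mathrm{Sp}}(\mathrm{cofib}(\varphi),W).$$
*The second coalgebra is $\Sigma^\infty\Omega^\infty W$ formed in $\mathrm{Lie}$.*

**Theorem C.** *The functor $\Sigma^\infty$ is an equivalence from simply connected pointed spaces to $2$-connective coalgebras equipped, at every prime, with a homotopy fixed point structure for Nikolaus's Frobenius action.*

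Nikolaus [Ni] announces forthcoming work with Riedel extending Yuan's theorem to non-finite settings, which may overlap with Theorem C. Theorems A and B do not use the coherent action.

### Method

The product rule of [BB2] makes $\Sigma^\infty_{\mathcal C}$ a coalgebra. Its $p$-adic endomorphism space turns out to be the discrete set $\{0,1\}$, so the Frobenius is $0$ or $1$. Our Artin–Schreier theorem then shows that $\mathcal C$ is formally monadic over coalgebras, with a monad that imposes this one equation. Discreteness removes all further coherence data.

The Artin–Schreier strategy comes from [Ma], and the use of pro-objects to control cofree coalgebras comes from [BaBu].

## 2. Framings

Functors between compactly generated categories are finitary unless stated otherwise. We identify them with their restrictions to compact objects, and pointwise constructions are performed there. We write $\mathrm{map}$ and $\mathrm{nat}$ for mapping spectra, and $D_n$ for the fibre of $P_n\to P_{n-1}$.

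We use the following facts from [Go], [HA, §6.1], [AC] and [BB1]. In them all functors are reduced.

**(G1)** $P_n$ preserves finite limits, and $P_n(FG)\simeq P_n(P_nF\circ P_nG)$.

**(G2)** If $\mathrm{Sp}(\mathcal C)=\mathrm{Sp}$, there are fibre sequences
$$P_k\mathrm{id}\to P_{k-1}\mathrm{id}\to\Omega^\infty\Sigma\big(\partial_k\mathrm{id}\otimes(\Sigma^\infty)^{\otimes k}\big)_{h\Sigma_k}.$$

**(G3)** The bar construction in the chain rule gives $\partial_n(\Sigma^\infty G)$ a natural finite filtration beginning with $\partial_nG$. The other layers are finite sums of terms $\partial_{n_1}G\otimes\dots\otimes\partial_{n_k}G$ with all $n_i<n$, shifted and tensored with derivatives of the identity. Likewise $\partial_n(F\Omega^\infty)$ is built from $\partial_nF$ and lower derivatives of $F$. Hence $\Sigma^\infty\circ-$ and $-\circ\Omega^\infty$ detect $P_n$-equivalences. This last statement holds for arbitrary stabilizations.

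**(G4)** If $\mathrm{Sp}(\mathcal C)=\mathrm{Sp}$, $F:\mathcal C\to\mathrm{Sp}$ and $M\in\mathrm{Sp}$, then
$$\mathrm{nat}\big(F,M\otimes(\Sigma^\infty)^{\otimes n}\big)\simeq\mathrm{map}\big(\partial_n(F\Omega^\infty),M\big).$$
To see this, use the adjunctions $\Sigma^\infty\dashv\Omega^\infty$ and $\mathrm{diag}\dashv\bigoplus$, and then multilinearize.

**Definition 2.1.** A *framing* of a pointed compactly generated category $\mathcal C$ consists of an equivalence $\mathrm{Sp}(\mathcal C)\simeq\mathrm{Sp}$ and a lift $U:\mathcal C\to\mathrm{coAlg}(\mathrm{Sp})$ of $\Sigma^\infty$. Put $K=U\Omega^\infty$. We require that each comultiplication $\Sigma^\infty\to(\Sigma^\infty)^{\otimes n}$ corresponds under (G4) to an equivalence $\partial_nK\to\mathbb S$.

Comultiplication is symmetric, so $D_nK(W)\simeq(W^{\otimes n})_{h\Sigma_n}$. We write $c:K\to\mathrm{id}$ for the counit of the adjunction.

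**Lemma 2.2.** *$\mathcal C$ admits a framing if and only if it is of Lie type.*

*Proof.* By [BB1], $\partial_*\mathrm{id}$ and $\partial_*(\Sigma^\infty\Omega^\infty)$ are bar–cobar dual. Under either hypothesis both are therefore termwise finite. In that case [BB2, §4.6] identifies the Koszul dual operad of $\partial_*\mathrm{id}$ with $\mathrm{coEnd}(\Sigma^\infty)$.

A coalgebra structure on $\Sigma^\infty$ is a map from the nonunital commutative operad to $\mathrm{coEnd}(\Sigma^\infty)$. By (G4) and finiteness, it is a framing exactly when this map is an equivalence. Finally, $\mathbb L$ is Koszul dual to the commutative operad, and Koszul duality is an involution on termwise finite operads. ∎

For $\mathcal S_*$ the diagonal gives a framing, by (G4) and the Yoneda lemma at $S^0$.

## 3. Jets and the Frobenius

Let $\mathcal D$ be pointed and compactly generated with stabilization $\mathrm{Sp}$, or let $\mathcal D=0$. Let $\mathrm{Poly}(\mathcal D)$ be the category of polynomial functors $\mathcal D\to\mathrm{Sp}$, not necessarily reduced, with the pointwise tensor product. Call such a functor *bounded* if all its derivatives, including $\partial_0F=F(0)$, are bounded below.

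Working in a larger universe, put
$$\mathcal V(\mathcal D)=\mathrm{Pro}(\mathrm{Poly}(\mathcal D)).$$
Its opposite is stable and presentably symmetric monoidal. The standard theory of commutative algebras therefore gives the following facts about coalgebras in $\mathcal V(\mathcal D)$.

- Cofiltered limits and totalizations are computed on underlying objects.
- Products are given by $A\times B=A\oplus B\oplus(A\otimes B)$.
- The cofree coalgebra on $V$ is $\Gamma V=\prod_{m\geq 1}(V^{\otimes m})^{h\Sigma_m}$, with limits formed in $\mathcal V(\mathcal D)$.

The termwise functors $P_n$ preserve all limits, and $V\simeq\lim_nP_nV$. For a functor $F:\mathcal D\to\mathrm{Sp}$, let $jF=\{P_nF\}_n$. This is the reflection of $F$ into $\mathcal V(\mathcal D)$. The functor $j$ is symmetric monoidal, since $P_n(F\otimes F')\simeq P_n(P_nF\otimes P_nF')$.

A *jet* is an object $Z\in\mathcal V(\mathcal D)$ for which every $P_nZ$ is constant and bounded. Jets form a stable symmetric monoidal subcategory $\mathcal J(\mathcal D)$. Note that $\mathcal J(0)$ is the category of bounded-below spectra.

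### Multiplicative coherence

Let $\mathrm{Surj}$ be the category of nonempty finite sets and surjections. For a symmetric monoidal category $\mathcal W$, let $\mathrm{Lax}(\mathcal W)$ be the category of nonunital lax symmetric monoidal functors $\mathrm{Surj}^{op}\to\mathcal W$. Coalgebras form the full subcategory of strong monoidal functors $I\mapsto Z^{\otimes I}$. Lax monoidal endofunctors of $\mathcal W$ act on $\mathrm{Lax}(\mathcal W)$.

The end formula for natural transformations gives the following principle.

**(L)** For a coalgebra $Z$ and $A\in\mathrm{Lax}(\mathcal W)$, the space $\mathrm{Map}(Z,A)$ is naturally a limit of products of the spaces $\mathrm{Map}_{\mathcal W}(Z^{\otimes I},A(J))$. Equivalences between such mapping spaces can therefore be checked on these terms.

### The Frobenius

The following is the coalgebraic Frobenius of [Ni], adapted to jets. Define lax symmetric monoidal functors
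$$H_pA=(A^{\otimes p})^{hC_p},\qquad t_pA=(A^{\otimes p})^{tC_p},$$
pointwise on functors and termwise on pro-objects. We use the Segal conjecture for $C_p$ in the form proved in [NS, III.1.7 and III.3.1]:

> The Tate diagonal $\beta_p:A\to t_pA$ is a lax symmetric monoidal transformation. It is a $p$-completion when $A$ is a bounded-below spectrum.

Let $Z$ be a coalgebra in ordinary functors or in jets. The projections $C_p\times I\to I$ give an equivariant coalgebra map $Z\to Z^{\otimes p}$. For a jet $Z$, the functor $\mathrm{Map}(Z,-)$ is corepresentable on $n$-excisive functors. So in both cases $\mathrm{Map}(Z,H_pA)\simeq\mathrm{Map}(Z,A^{\otimes p})^{hC_p}$. By (L) we obtain a natural map of lax monoidal functors
$$\alpha_p:Z\to H_pZ\to t_pZ.$$

Let $\tau_pZ=\Sigma^{-1}\mathbb S/p^\infty\otimes Z$, with its coalgebra map $\iota_p:\tau_pZ\to Z$, so that $\tau Z=\bigoplus_p\tau_pZ$. For jets $Z$ and $A$, the Segal conjecture gives equivalences
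$$\mathrm{Map}(\tau_pZ,A)\xrightarrow{\ \simeq\ }\mathrm{Map}(\tau_pZ,t_pA)\xleftarrow{\ \simeq\ }\mathrm{Map}(Z,t_pA).\tag{1}$$
For coalgebras these also hold in $\mathrm{Lax}$, by (L). Thus $\alpha_p$ corresponds to a natural coalgebra map $\varphi_p:\tau_pZ\to Z$, while $\beta_p$ corresponds to $\iota_p$. Put $\varphi=(\varphi_p):\tau Z\to Z$.

Given a set of primes $\Pi$, let $e_p=1$ for $p\in\Pi$ and $e_p=0$ otherwise. Put $\varepsilon=(e_p\iota_p)$, and define the coalgebra
$$\Lambda Z=\mathrm{coeq}(\varphi,\varepsilon:\tau Z\rightrightarrows Z).$$
Its underlying jet is $\mathrm{cofib}(\varphi-\varepsilon)$.

**Proposition 3.1.** *Let $\mathcal C$ be framed, and regard $U$ as a coalgebra in $\mathcal J(\mathcal C)$. Then $\mathrm{Map}_{\mathrm{coAlg}}(\tau_pU,U)$ is the discrete space $\{0,\iota_p\}$.*

*Proof.* By (G4) and the framing condition, comultiplication induces equivalences
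$$\mathrm{Map}(M,M_1\otimes\dots\otimes M_n)\simeq\mathrm{Map}\big(M\otimes U,\ (M_1\otimes U)\otimes\dots\otimes(M_n\otimes U)\big)$$
for all $n\ge1$. So $M\mapsto M\otimes U$ is a fully faithful map of nonunital operads between the opposite categories. It is therefore fully faithful on coalgebras.

The space in question is thus $\mathrm{Map}_{\mathrm{coAlg}}(\tau_p\mathbb S,\mathbb S)$. Identify $p$-torsion with $p$-complete spectra, dualize, and adjoin a unit. The space becomes that of $\mathbb S_p^\wedge$-algebra maps $\mathbb S^\wedge_p\times\mathbb S^\wedge_p\to\mathbb S^\wedge_p$. By étaleness [HA, §7.5], this is the discrete set of idempotents of $\mathbb Z_p$. ∎

Until §9 we **define** $\Pi(\mathcal C)$ to be the set of $p$ for which $\varphi_p\simeq\iota_p$ on $U$. Proposition 9.2 reconciles this with Theorem A.

Through §7, $\mathcal C$ is framed and $\varepsilon,\Lambda$ refer to $\Pi(\mathcal C)$. We have homotopies of lax monoidal maps
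$$\alpha_p\simeq e_p\beta_p:\ UX\to t_pUX,\tag{2}$$
natural in compact $X$. Each $U^{\otimes I}$ is left Kan extended from compact objects, so by (L) these homotopies extend naturally to all $X\in\mathcal C$.

## 4. Limits of extended powers

For $H\le\Sigma_m$ with $m\geq 2$, put $E_H(W)=(W^{\otimes m})_{hH}$ and
$$R_H(W)=\lim_k\Sigma^kE_H(\Sigma^{-k}W)=\lim_k\big(S^{-k\bar\rho}\otimes W^{\otimes m}\big)_{hH}.$$
Here $\bar\rho$ is the reduced permutation representation. The transition maps are induced by the Euler class $a:S^{-\bar\rho}\to S^0$.

These limits govern stable power operations [GL]. The next lemma is closely related to the calculation in [AGM]. We prove it from the $C_p$ case.

**Lemma 4.1.** *Let $W$ be bounded below.*

1. *If $m$ is composite, then $R_{\Sigma_m}(W)=0$.*
2. *The projection $R_{C_p}(W)\to R_{\Sigma_p}(W)$ is an equivalence, and both sides are $\Sigma^{-1}W_p^\wedge$.*

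*Proof.* **Reduction to prime powers.** For $H'\le H$, let $e$ be the transfer composite $\mathbb S\to\Sigma^\infty_+H/H'\to\mathbb S$, which has degree $[H:H']$. If $H'$ is intransitive, then $a$ is null on $H'$, so $ea=0$.

Take $H'=1$. On each term of the tower, every homotopy group of the cofibre of $e$ has bounded exponent. So $e$ becomes invertible after applying $\mathrm{map}(\mathbb Q,-)$, and $\mathrm{map}(\mathbb Q,R_HW)=0$. It therefore suffices to work modulo each prime $p$.

Taking $H'$ to be a Sylow $p$-subgroup shows that $R_H(W)/p=0$ unless $m$ is a power of $p$.

**Wreath products.** The class $a$ is an equivalence on $C_p$-Tate constructions. The limit of the corresponding tower of homotopy fixed points is zero, because $a$ is nonequivariantly null. Hence
$$R_{C_p}(W)\simeq\Sigma^{-1}t_pW\simeq\Sigma^{-1}W_p^\wedge.$$

Put $Y_l=\Sigma^lE_H\Sigma^{-l}W$. The tower for $H\wr C_p$ is the diagonal of the double tower $\Sigma^kE_{C_p}\Sigma^{-k}Y_l$. Each $Y_l$ is bounded below, so
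$$R_{H\wr C_p}(W)\simeq\lim_lR_{C_p}(Y_l)\simeq\Sigma^{-1}R_H(W)^\wedge_p.\tag{3}$$

By transfer, $R_{\Sigma_{p^j}}/p$ is a natural retract of $\Sigma^{-1}R_{\Sigma_{p^{j-1}}}/p$ for $j\geq 2$. So only $m=p$ and $m=p^2$ remain.

For $j=1,2$, the functor $R_{\Sigma_{p^j}}/p$ is a natural retract of $W\mapsto\Sigma^{-j}W/p$. Such a retract and its complement preserve uniformly bounded-below colimits. We may therefore take $W=\mathbb S$. Then $R_{\Sigma_{p^j}}(\mathbb S)$ is a retract of $\Sigma^{-j}\mathbb S^\wedge_p$, so it is either zero or the whole spectrum.

**The case $m=p$.** The generator $\theta:S^{-1}\to R_{C_p}(\mathbb S)$ maps to a unit of $\pi_0\mathbb F_p^{tC_p}$. So for large $k$ it has nonzero mod $p$ Hurewicz image in $\Sigma^kE_{C_p}S^{-k}$.

Let $x$ generate $H_{-k}S^{-k}$. Up to a unit and suspension, this image is $y=e_{k(p-1)-1}\otimes x^{\otimes p}$, where $e_i$ now denotes the usual generator of $H_i(C_p)$. In $H_*E_{\Sigma_p}S^{-k}$ it becomes the nonzero class $\beta Q^0x$, or $Q^{-1}x$ if $p=2$. So the retract is the whole spectrum.

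**The case $m=p^2$.** By (3), a generator $g$ of $\pi_{-2}R_{C_p\wr C_p}(\mathbb S)$ is obtained by applying $\theta$ to the generator of $\pi_{-2}R_{C_p}(S^{-1})$. At a large stage $k$, its Hurewicz image is a unit times the nonzero class $e_{(k+1)(p-1)-1}\otimes y^{\otimes p}$.

In $H_*E_{\Sigma_{p^2}}S^{-k}$ this class becomes a unit times $\beta Q^0\beta Q^0x$, or $Q^{-1}Q^{-1}x$ if $p=2$. These vanish by the Adem relations $Q^0\beta Q^0=\beta Q^0Q^0$ and $Q^{2s+1}Q^s=0$ [BMMS, III.1.1].

If the retract were the whole spectrum, $g$ would be a $p$-adic unit times the transfer of its projection. Its Hurewicz image would then vanish, a contradiction. ∎

## 5. Jets of functors

Let $\mathcal X=\mathcal X(\mathcal D,\mathcal C)$ be the category of sequences $G=(G_n)$, where $G_n:\mathcal D\to\mathcal C$ is reduced and $n$-excisive with bounded-below derivatives, together with equivalences $P_nG_{n+1}\simeq G_n$. Finite limits in $\mathcal X$ are computed levelwise.

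Let $\mathcal Y$ be the category of coalgebras in reduced jets on $\mathcal D$. Define
$$U_*:\mathcal X\to\mathcal Y,\qquad U_*G=\lim_n j(UG_n).$$
Then $P_nU_*G=P_n(\Sigma^\infty G_n)$. By (G3) and induction, $G$ has bounded-below derivatives if and only if $\Sigma^\infty G$ does.

Evaluate (2) on $G_n$ and compose with $t_pUG_n\to t_pj(UG_n)$. By (L) the resulting homotopy descends uniquely to $j(UG_n)$. Passing to the limit and using (1), we obtain a homotopy of coalgebra maps, natural in $G$:
$$\varphi\simeq\varepsilon:\ \tau U_*G\to U_*G.\tag{4}$$

**Lemma 5.1.** *The functor $U_*:\mathcal X\to\mathrm{coAlg}(\mathcal V(\mathcal D))$ preserves finite limits.*

*Proof.* It preserves the zero object. For products, by (G1) it suffices to show that
$$\Sigma^\infty(X\times Y)\to\Sigma^\infty X\oplus\Sigma^\infty Y\oplus(\Sigma^\infty X\otimes\Sigma^\infty Y)$$
is an equivalence on all derivatives. By (G3) we may precompose with $\Omega^\infty$. In bidegrees $(i,0)$ and $(0,j)$ the map is the identity. In the other bidegrees it is a map $\partial_{i+j}K\to\partial_iK\otimes\partial_jK$. By coassociativity, this is compatible with the given equivalences of both sides with $\mathbb S$.

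Now write a pullback $G^{-1}=G'\times_GG''$ as the totalization of $G^\bullet=G'\times G^{\times\bullet}\times G''$. Call an augmented cosimplicial spectrum *finite* if $X^{-1}\to\mathrm{Tot}_sX^\bullet$ is an equivalence for all large $s$. Finite objects are closed under shifts and extensions. By Eilenberg–Zilber they are also closed under tensor products.

Each $\partial_nG^\bullet$ is finite, since $\partial_n$ preserves finite limits. By (G3), each $\partial_n(\Sigma^\infty G^\bullet)$ is finite. Hence $U_*G^{-1}\simeq\mathrm{Tot}\,U_*G^\bullet$ in $\mathcal V(\mathcal D)$, and so also in coalgebras. Since $U_*$ preserves products, this totalization is the required pullback. ∎

## 6. The Artin–Schreier theorem

For $W\in\mathrm{Poly}(\mathcal D)$, the functor $F\mapsto F\circ W$ is exact and symmetric monoidal. It extends to a functor $\mathcal V(\mathrm{Sp})\to\mathcal V(\mathcal D)$, written $V\mapsto V[W]$. This extension preserves limits, cofree coalgebras, and limits of coalgebras.

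Write $K[W]$ for $(jK)[W]$. If $W$ is reduced and bounded, then $K[W]=U_*(\Omega^\infty W)$ by (G1).

**Theorem 6.1.** *For each prime $p$, choose any homotopy*
$$h_p:\ t_p(c)\,\alpha_p\simeq e_p\,\beta_p\,c$$
*of natural transformations $K\to t_p$ on finite spectra. (One is given by (2).) Let $Z\in\mathrm{coAlg}(\mathcal J(\mathcal D))$ and let $W\in\mathrm{Poly}(\mathcal D)$ be bounded. Then the map*
$$\mathrm{Map}_{\mathrm{coAlg}}(Z,K[W])\to\mathrm{Map}(\Lambda Z,W),$$
*which sends $g$ to $cg$ together with the homotopies induced by the $h_p$ and (1), is an equivalence.*

*Proof.* We work with reduced objects and coalgebras in $\mathcal V(\mathrm{Sp})$. Call $V$ *negligible* if $\mathrm{map}(Z,V[W])=0$ for all $Z$ and $W$ as in the statement.

**Step 1: a cell decomposition.** For a coalgebra $A$, put $\pi A=\lim_k\Sigma^k\Omega^kA$. Here $\Omega$ is formed in coalgebras, and $\Sigma$ and the limit on underlying objects. This is dual to the description of André–Quillen homology by stabilization [BM].

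The functor $\pi$ preserves finite limits, by the dual of [HA, 6.1.1.28]. Moreover $\pi\Gamma V\simeq V$, because the Euler classes are nonequivariantly null.

Suppose a coalgebra map $g:A\to A'$ is a $P_{m-1}$-equivalence. Then $g^{\otimes i}$ is a $P_m$-equivalence for $i\ge2$. The Tot tower of $\Omega A=\mathrm{Tot}\,A^{\times\bullet}$ has layers $\Sigma^{-i}A^{\otimes i}$ for $i\ge1$. So $P_m\mathrm{cofib}(\Omega g)\simeq\Sigma^{-1}P_m\mathrm{cofib}(g)$. Iterating gives
$$P_m\mathrm{cofib}(\pi g)\simeq P_m\mathrm{cofib}(g).\tag{5}$$
By induction on $m$, a coalgebra map is a $P_m$-equivalence if and only if its image under $\pi$ is.

Now let $f:A\to B$ be any coalgebra map, and put $N=\mathrm{cofib}(\pi f)$. We construct factorizations $f_m:A\to B_m$, starting with $B_0=B$, such that
$$\mathrm{cofib}(\pi f_m)=\mathrm{fib}(N\to P_mN).$$
Given $f_{m-1}$, equation (5) identifies $P_m\mathrm{cofib}(f_{m-1})$ with $D_mN$. This gives a coalgebra map $B_{m-1}\to\Gamma(D_mN)$ with a nullhomotopy on $A$. Let $B_m$ be its fibre. Applying $\pi$ verifies the displayed formula.

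Each $f_m$ is a $P_m$-equivalence, so $A\simeq\lim B_m$. We conclude:

> If every $D_mN$ is negligible, then $\mathrm{Map}_{\mathrm{coAlg}}(Z,A[W])\to\mathrm{Map}_{\mathrm{coAlg}}(Z,B[W])$ is an equivalence.

**Step 2: a model for the target.** Let $H_p^f$ be the $C_p$-homotopy fixed points of $\mathrm{id}^{\otimes p}$, formed in $\mathcal V(\mathrm{Sp})$. Let $T_p$ be the cofibre of the norm $E_{C_p}\to H_p^f$, and put $T=\prod_pT_p$.

The object $T_p$ is a pro-object of $p$-homogeneous functors, and it receives a map from $t_p$. As in §3, $\mathrm{Map}(Z,t_pW)\simeq\mathrm{Map}(Z,T_p[W])$.

Define $\delta:\Gamma(\mathrm{id})\to T$ to have components
$$\delta_p=\big(\Gamma(\mathrm{id})\to H_p^f\to T_p\big)-e_p\big(\Gamma(\mathrm{id})\to\mathrm{id}\xrightarrow{\beta_p}t_p\to T_p\big).$$
Let $F$ be the fibre of $\delta$ in $\mathcal V(\mathrm{Sp})$. Let $B$ be the fibre in coalgebras of the adjoint map $\Gamma(\mathrm{id})\to\Gamma T$. By (1),
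$$\mathrm{Map}_{\mathrm{coAlg}}(Z,B[W])\simeq\mathrm{fib}\Big(\mathrm{Map}(Z,W)\xrightarrow{(\varphi-\varepsilon)^*}\mathrm{Map}(\tau Z,W)\Big)=\mathrm{Map}(\Lambda Z,W).$$

The counit $c$ and the homotopies $h_p$ define a coalgebra map $f:jK\to B$, which induces the map in the statement. We apply Step 1 to $f$.

**Step 3: computing $N$.** Put $QV=\lim_k\Sigma^k(V\circ\Sigma^{-k})$. This functor preserves limits and commutes with $D_m$. For $m\geq 2$ it kills $\mathrm{id}^{\otimes m}$, and hence also homotopy fixed points of $\mathrm{id}^{\otimes m}$ formed in $\mathcal V(\mathrm{Sp})$.

Call an object or a coalgebra $A$ *linear* if the canonical map $A\circ\Sigma^{-1}\to\Omega A$ is an equivalence. For linear coalgebras, $\pi A\simeq QA$ naturally.

The coalgebra $jK$ is linear, by Lemma 5.1 applied to $\Omega^\infty\in\mathcal X(\mathrm{Sp},\mathcal C)$. The object $T_p$ is linear, because the cofibre of the Euler class has finitely many free $C_p$-cells, and the norm is an equivalence on these. Hence $\Gamma(\mathrm{id})$, $\Gamma T$ and $B$ are linear.

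Since $\pi$ preserves fibres, the map $QB\to QF$ is an equivalence. Therefore
$$D_mN\simeq\mathrm{cofib}(QD_mK\to QD_mF).$$

**Step 4: the layers are negligible.** For $H\le\Sigma_m$, the functors $\Sigma^kE_H\Sigma^{-k}W$ are all $n$-excisive for a single $n$. Hence
$$\mathrm{map}\big(Z,(QE_H)[W]\big)\simeq\mathrm{nat}(P_nZ,R_H\circ W).\tag{6}$$

For $m=1$, the map $D_1K\to D_1F=\mathrm{id}$ is an equivalence.

For composite $m$, we have $D_mT=0$, so $QD_mF=0$. Also $QD_mK=QE_{\Sigma_m}$ is negligible, by (6) and Lemma 4.1(1).

For $m=p$ prime, the map
$$D_pF=\mathrm{fib}\big((\mathrm{id}^{\otimes p})^{h\Sigma_p}\to T_p\big)\longrightarrow\mathrm{fib}(H^f_p\to T_p)=E_{C_p}$$
is a $Q$-equivalence. Let $u:E_{\Sigma_p}=D_pK\to E_{C_p}$ be the resulting map. Its composite with the transfer $E_{C_p}\to\mathrm{id}^{\otimes p}$ is induced by comultiplication.

By the framing condition, $\partial_pu:\mathbb S\to\bigoplus_{\Sigma_p/C_p}\mathbb S$ therefore has degree one in each coordinate. So the composite of $u$ with the projection $E_{C_p}\to E_{\Sigma_p}$ has degree $(p-1)!$ on derivatives, and is an equivalence mod $p$.

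By Lemma 4.1(2), $u$ induces an equivalence $R_{\Sigma_p}\to R_{C_p}$ on bounded-below spectra. By (6), $D_pN$ is negligible. ∎

## 7. Monadicity and rigidity

**Theorem 7.1.** *The functor $U_*:\mathcal X\to\mathcal Y$ is monadic. The unit of its monad $\Theta$ at $Z$ is equivalent to $Z\to\Lambda Z$.*

*Proof.* **The left adjoint.** By Lemma 5.1, $G\mapsto\mathrm{Map}(Z,U_*G)$ is left exact. It is therefore corepresented by a pro-object $\mathbf L$ of $\mathcal X$.

The pro-object $P_n\Sigma^\infty\mathbf L$ corepresents $W\mapsto\mathrm{Map}(Z,K[W])$ on reduced bounded $n$-excisive functors. By Theorem 6.1 it is constant, with value $P_n\Lambda Z$.

Apply (G2) to $\mathbf L$, and then apply $P_n$. The third term depends only on $P_n\Sigma^\infty\mathbf L$, so it is constant. Constant pro-objects are closed under finite limits. By induction on $k$, every $P_n(P_k\mathrm{id}\circ\mathbf L)$ is constant.

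Taking $k=n$ shows that $P_n\mathbf L$ is constant, say with value $L_n$. These values form an object $LZ\in\mathcal X$, and
$$\mathrm{Map}(Z,U_*G)=\lim_n\mathrm{Map}(Z,U_*G_n)=\lim_n\mathrm{Map}(L_n,G_n)=\mathrm{Map}(LZ,G).$$

**The monad.** By (4), the unit $Z\to U_*LZ$ extends to a coalgebra map $\Lambda Z\to U_*LZ$. Mapping the underlying jets into a reduced bounded polynomial functor $W$ gives
$$\mathrm{Map}(U_*LZ,W)\simeq\mathrm{Map}_{\mathcal X}(LZ,\Omega^\infty W)\simeq\mathrm{Map}_{\mathcal Y}(Z,K[W])\to\mathrm{Map}(\Lambda Z,W).$$
By naturality of (4), the last map is that of Theorem 6.1. Such $W$ detect equivalences of reduced jets, so $\Lambda Z\simeq U_*LZ$.

**Monadicity.** The functor $U_*$ is conservative by (G3). Let $G_\bullet$ be a $U_*$-split simplicial object. Form its realization levelwise in the categories of reduced $n$-excisive functors.

The functor $P_n(\Sigma^\infty\circ-)$ is a left adjoint, so it takes this realization to the split colimit, which is bounded. The realization therefore lies in $\mathcal X$ and is preserved by $U_*$. Now apply the Barr–Beck theorem [HA, 4.7.3.5]. ∎

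**Lemma 7.2.** *Let $\Theta$ be a monad on a category $\mathcal Y$, and let $B\in\mathcal Y$. Suppose that the iterated unit induces an equivalence $\mathrm{Map}(\Theta^kB,B)\to\mathrm{Map}(B,B)$ for every $k$. Then the space of $\Theta$-algebra structures on $B$ is contractible.*

*Proof.* Let $\mathcal M=\mathrm{End}(\mathcal Y)$, and let $\mathcal M[B]$ be the monoidal category of pairs $(F,\,FB\to B)$. By [HA, §4.7.1], algebra structures on $B$ are lifts of the algebra $\Theta$ along the monoidal right fibration $\mathcal M[B]\to\mathcal M$.

Passing to objects under the monoidal unit does not change the categories of algebras. After doing so, the fibre over $\mathrm{id}\to F$ is the space of retractions of $B\to FB$.

By hypothesis these fibres are contractible over the full monoidal subcategory spanned by the $\Theta^k$. The fibration is an equivalence over that subcategory, so $\Theta$ lifts uniquely. ∎

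Now let $\mathcal D$ also be framed, so that $U_{\mathcal D}\in\mathcal Y$. A *framed jet* $\mathcal D\to\mathcal C$ is an object $G\in\mathcal X$ with an equivalence of coalgebras $U_*G\simeq U_{\mathcal D}$.

**Theorem 7.3.** *The space of framed jets is contractible if $\Pi(\mathcal D)=\Pi(\mathcal C)$, and empty otherwise.*

*Proof.* If a framed jet exists, then (4) gives $\Pi(\mathcal D)=\Pi(\mathcal C)$.

Conversely, assume this equality and put $B=U_{\mathcal D}$. By Theorem 7.1, framed jets are $\Theta$-algebra structures on $B$. For every $Z\in\mathcal Y$,
$$\mathrm{Map}(\Lambda Z,B)=\mathrm{eq}\big(\varphi^*,\varepsilon^*:\mathrm{Map}(Z,B)\rightrightarrows\mathrm{Map}(\tau Z,B)\big).$$
The two maps agree on components, because
$$g\varphi_Z\simeq\varphi_B\,\tau g\simeq\varepsilon_B\,\tau g\simeq g\varepsilon_Z.$$

Suppose $\mathrm{Map}(\tau Z,B)$ is discrete. Then $\mathrm{Map}(\Lambda Z,B)\to\mathrm{Map}(Z,B)$ is an equivalence. Moreover $\tau\Lambda Z$ is a coequalizer of two maps $\tau Z\rightrightarrows\tau Z$, so $\mathrm{Map}(\tau\Lambda Z,B)$ is again discrete.

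By Proposition 3.1, $\mathrm{Map}(\tau B,B)$ is discrete. Induction on $k$ now verifies the hypothesis of Lemma 7.2. ∎

## 8. From jets to Goodwillie towers

We recall what we need from [He, Ch. 1]. An adjunction $F\dashv R$ of pointed compactly generated categories is a *weak $n$-excisive approximation* if the identity of its target is $n$-excisive and the maps $P_n\mathrm{id}\to RF$ and $P_n(FR)\to\mathrm{id}$ are equivalences.

Restriction along such an $F$ is conservative on $n$-excisive functors. The functor $\mathcal C\to\mathcal P_n\mathcal C$ is the unique such approximation whose target is an $n$-excisive category. It is natural for functors preserving colimits and compact objects.

**Lemma 8.1.** *Let $q:\mathcal A\to\mathcal A'$ be a functor preserving finite colimits between small pointed categories with finite colimits. Suppose that:*

1. *$\mathrm{Map}(a,-)\to\mathrm{Map}(qa,q-)$ is a $P_n$-equivalence for every $a$;*
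2. *every object of $\mathcal A'$ has an iterated suspension in the essential image of $q$.*

*Then $\mathcal P_n\mathrm{Ind}\,\mathcal A\to\mathcal P_n\mathrm{Ind}\,\mathcal A'$ is an equivalence.*

*Proof.* It suffices to show that $F:\mathrm{Ind}\,\mathcal A\to\mathcal P_n\mathrm{Ind}\,\mathcal A'$, with right adjoint $R$, is a weak $n$-excisive approximation. By (1), for $a,b\in\mathcal A$,
$$\mathrm{Map}(a,RFb)=\mathrm{Map}(qa,P_n\mathrm{id}(qb))\simeq\mathrm{Map}(a,P_n\mathrm{id}(b)).$$
This is the unit condition.

By Goodwillie's construction of $P_n$, the value of an $n$-excisive functor at $X$ is naturally a finite limit of its values on finite wedges of $\Sigma^kX$, for any $k$. So by (2), restriction along $q$ is conservative on $n$-excisive functors. The same then holds for $F$.

By (G1), the unit condition and the triangle identity, $P_n(FR)\to\mathrm{id}$ becomes an equivalence after restriction along $F$. It is therefore an equivalence. ∎

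**Proposition 8.2.** *A framed jet $G:\mathcal D\to\mathcal C$ induces an equivalence of towers $\{\mathcal P_n\mathcal D\}\simeq\{\mathcal P_n\mathcal C\}$.*

*Proof.* The framed jet gives compatible $P_n$-equivalences $\gamma_n:\Sigma^\infty_{\mathcal C}G_n\to\Sigma^\infty_{\mathcal D}$. They commute with $m$-fold comultiplication for $m\le n$.

We first claim that the mate $G_n\Omega^\infty_{\mathcal D}\to\Omega^\infty_{\mathcal C}$ is a $P_n$-equivalence. Applying $P_n\Sigma^\infty$ gives a map $P_nK_{\mathcal D}\to P_nK_{\mathcal C}$ compatible with the maps to $\mathrm{id}^{\otimes m}$ for $m\leq n$. By the framing conditions it is an equivalence on derivatives. The claim follows from (G3).

Let $\mathcal G_n$ be the category of triples $(X,Y,f)$, where $X\in\mathcal C^\omega$, $Y\in\mathcal D^\omega$, and $f:X\to G_nY$ induces via $\gamma_n$ an equivalence $\Sigma^\infty X\simeq\Sigma^\infty Y$. It is pointed and has componentwise finite colimits. We check that both projections satisfy Lemma 8.1.

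*Condition (1).* Mapping spaces in $\mathcal G_n$ are
$$\mathrm{Map}(X,X')\times_{\mathrm{Map}(X,G_nY')}\mathrm{Map}(Y,Y').$$
It suffices to show that both maps to the middle term are $P_n$-equivalences, as functors of $(X',Y',f')$.

The transformation $f':X'\to G_nY'$ is a $P_n$-equivalence after applying $\Sigma^\infty$, and hence is one by (G3). This handles the left map.

For the right map, by (G3) we may substitute $Y'=\Omega^\infty W$. The composite
$$\mathrm{Map}(Y,\Omega^\infty W)\to\mathrm{Map}(X,G_n\Omega^\infty W)\to\mathrm{Map}(X,\Omega^\infty W)$$
is an equivalence, and the second map is a $P_n$-equivalence by the claim.

*Condition (2).* We have $\mathrm{Sp}^\omega=\mathrm{colim}(\mathcal C^\omega\xrightarrow{\Sigma}\mathcal C^\omega\to\cdots)$, and likewise for $\mathcal D$. No idempotent completion is needed, since filtered colimits preserve idempotent completeness [HTT, §4.4.5].

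So given either $X$ or $Y$, after suspending it we can find the other, together with an equivalence $\Sigma^\infty X\simeq\Sigma^\infty Y$. Its adjoint is a map
$$X\to\Omega^\infty\Sigma^\infty Y=P_1G_n(Y)=\mathrm{colim}_k\,\Omega^kG_n\Sigma^kY.$$
By compactness it comes from a map $\Sigma^kX\to G_n\Sigma^kY$, which is an object of $\mathcal G_n$.

We obtain equivalences $\mathcal P_n\mathcal C\leftarrow\mathcal P_n\mathrm{Ind}\,\mathcal G_n\to\mathcal P_n\mathcal D$. The functors $\mathcal G_{n+1}\to\mathcal G_n$ make them compatible as $n$ varies. ∎

## 9. Proofs of Theorems A and B

**Proposition 9.1.** *$\Pi(\mathcal S_*)$ is the set of all primes, and $\Pi(\mathrm{Lie})$ is empty. Every set of primes $\Pi$ equals $\Pi(\mathcal C_\Pi)$ for some framed category $\mathcal C_\Pi$.*

*Proof.* On the coalgebra $\Sigma^\infty S^0$, both $\alpha_p$ and $\beta_p$ are the unit of $\mathbb S^{tC_p}$. So $p\in\Pi(\mathcal S_*)$.

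For Lie algebras, $\Sigma^\infty\circ\mathrm{free}=\mathrm{id}$, and $\mathrm{nat}(\mathrm{id},H_p)=0$ by (G4). So $\alpha_p$ vanishes on free algebras, and $p\notin\Pi(\mathrm{Lie})$.

For general $\Pi$ we mix the two theories, in the manner of Zabrodsky. Let $\Pi'$ be the complement of $\Pi$. A subscript $(\Pi)$ means that the primes outside $\Pi$ are inverted.

Quillen [Qu] identifies simply connected rational spaces with $2$-connective rational $\mathbb L$-algebras, taking $S^2$ to $\mathrm{free}(S^2)$. Put
$$\mathcal C_\Pi=\mathcal S^{\ge2}_{*,(\Pi)}\times_{\mathcal S^{\ge2}_{*,\mathbb Q}}\mathrm{Lie}^{\ge2}_{(\Pi')}.$$
The rationalization functors preserve colimits and finite limits, so these are computed componentwise.

The object $\sigma=(S^2_{(\Pi)},\mathrm{free}(S^2)_{(\Pi')})$ is compact. By Mayer–Vietoris, $\pi_i\mathrm{Map}(\sigma,(X,L))$ localizes to $\pi_{i+2}X$ at $\Pi$ and to $\pi_{i+2}L$ at $\Pi'$. So $\sigma$ detects equivalences, and $\mathcal C_\Pi$ is compactly generated.

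Quillen's equivalence induces an exact autoequivalence of $\mathrm{Sp}_{\mathbb Q}$ fixing $\Sigma^2\mathbb Q$, which is therefore the identity. Hence
$$\mathrm{Sp}(\mathcal C_\Pi)=\mathrm{Sp}_{(\Pi)}\times_{\mathrm{Sp}_{\mathbb Q}}\mathrm{Sp}_{(\Pi')}\simeq\mathrm{Sp},$$
and $\Sigma^\infty$ and $\Omega^\infty$ are computed componentwise.

The framings of $\mathcal S_*$ and $\mathrm{Lie}$ give two coalgebra structures on the rational functor $\Sigma^\infty$. By the argument of (G4), its coendomorphism operad is the ordinary commutative operad over $\mathbb Q$. A coalgebra structure is thus determined by its binary comultiplication, which is a scalar multiple of the diagonal. Both scalars here are nonzero. After rescaling the identification of the two rational functors $\Sigma^\infty$, the structures agree.

They now glue to a lift $U$ of $\Sigma^\infty$ on $\mathcal C_\Pi$. Localized at $\Pi$, the Taylor tower of $K$ is that for spaces. Localized at $\Pi'$, it is that for Lie algebras. So $\partial_nK\to\mathbb S$ is an equivalence at every prime, and $U$ is a framing.

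Finally, $\varphi_p$ on $U\sigma$ is determined by the $p$-localization of this coalgebra. It is $\iota_p\neq0$ for $p\in\Pi$, and $0$ for $p\in\Pi'$. ∎

**Proposition 9.2.** *For framed $\mathcal C$, a prime $p$ lies in $\Pi(\mathcal C)$ if and only if $P_pK\to\mathrm{id}$ has no $p$-local section. In particular, $\Pi(\mathcal C)$ depends only on the unframed Goodwillie tower of $\mathcal C$.*

*Proof.* By (G1) and the counit condition of §8, the map $P_pK\to\mathrm{id}$ is the same for $\mathcal C$ and for $\mathcal P_p\mathcal C$. So it is an invariant of the tower.

Let $p\in\Pi(\mathcal C)$ and suppose there is a $p$-local section. By (2), $\beta_p:\mathrm{id}\to t_p$ then factors through $(\mathrm{id}^{\otimes p}_{(p)})^{hC_p}$. By (G4) it is null, contradicting the Segal conjecture.

Let $p\notin\Pi=\Pi(\mathcal C)$. By Theorem 7.3 and Proposition 8.2 we may replace $\mathcal C$ by $\mathcal C_\Pi$. Then $P_pK$ agrees $p$-locally with the corresponding functor for Lie algebras. For Lie algebras $K=\bigoplus_{n\ge1}(\mathrm{id}^{\otimes n})_{h\Sigma_n}$ [BB2, §5.2], and the counit splits. ∎

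**Proof of Theorem A.** Choose framings using Lemma 2.2. By Proposition 9.2 the two definitions of $\Pi$ agree. Part (3) is Theorem 7.3. Part (2) follows from Proposition 9.1 and Lemma 2.2. Part (1) follows from Theorem 7.3 and Propositions 8.2 and 9.2. ∎

**Proof of Theorem B.** Take $\mathcal D=0$, and $\mathcal C=\mathcal S_*$ or $\mathrm{Lie}$. In both cases, for connected $W$ the connectivity of $K(W)\to P_nK(W)$ tends to infinity. Hence $K(W)^{\otimes i}\simeq\lim_nP_nK(W)^{\otimes i}$ for all $i$. By (L),
$$\mathrm{Map}_{\mathrm{coAlg}}(Z,K(W))\simeq\mathrm{Map}_{\mathrm{coAlg}}(Z,K[W]).$$
Now apply Theorem 6.1, with any choice of the $h_p$, and Proposition 9.1. ∎

## 10. Proof of Theorem C

We use two further results.

- Nikolaus [Ni, Theorem 1.3]: the Frobenius $\beta_p^{-1}\alpha_p$ extends to an action of the monoidal category $B\mathbb N$ on bounded-below $p$-complete counital coalgebras.
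- Blomquist–Harper [BlH]: the functor $\Sigma^\infty:\mathcal S_*^{\ge2}\to\mathrm{Sp}^{\ge2}$ is comonadic.

Pointed counital coalgebras are equivalent to non-counital ones. So $B\mathbb N$ acts on the presentable category $\mathcal Y_p$ of connective $p$-complete coalgebras. The target in Theorem C is
$$\mathcal F=\mathrm{coAlg}(\mathrm{Sp})^{\ge2}\times_{\prod_p\mathcal Y_p}\prod_p\mathcal Y_p^{hB\mathbb N}.$$

The terminal counital coalgebra is canonically a fixed point. Extending by colimits and passing to pointed objects gives functors $\mathcal S_*\to\mathcal Y_p^{hB\mathbb N}$. These define the functor $\Sigma^\infty:\mathcal S^{\ge2}_*\to\mathcal F$.

**Free fixed points.** The category $\mathcal Y_p^{hB\mathbb N}$ consists of the colimit-preserving $\mathrm{PSh}(B\mathbb N)$-linear functors $\mathcal S\to\mathcal Y_p$. The forgetful functor $V$ to $\mathcal Y_p$ is restriction along $\mathrm{colim}:\mathrm{PSh}(B\mathbb N)\to\mathcal S$.

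The right adjoint of $\mathrm{colim}$ preserves colimits. It is linear, because the unit generates $\mathrm{PSh}(B\mathbb N)$ under colimits. Restriction along it is therefore a left adjoint $\Phi$ of $V$, and
$$V\Phi Z=\mathrm{colim}_{B\mathbb N}Z=\mathrm{coeq}(\varphi_p,\mathrm{id}).$$
The functor $V$ is conservative and preserves colimits, so it is monadic.

**Cofree objects.** Let $W$ be $2$-connective and $K=\Sigma^\infty\Omega^\infty$. We claim that for $A\in\mathcal Y_p^{hB\mathbb N}$, the map
$$\mathrm{Map}_{\mathcal Y_p^{hB\mathbb N}}(A,K(W)_p^\wedge)\to\mathrm{Map}(A,W_p^\wedge)\tag{7}$$
is an equivalence.

For $A=\Phi Z$, it is the map of Theorem B for $\tau_pZ$, where $h_p$ comes from the natural fixed point structure on $K$. So it is an equivalence in this case. Both sides take colimits in $A$ to limits, and the claim follows.

Now let $A\in\mathcal F$. Theorem B, applied to $A$ and to $\tau A$, shows that the square
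$$\begin{array}{ccc}\mathrm{Map}_{\mathrm{coAlg}}(A,KW)&\longrightarrow&\prod_p\mathrm{Map}_{\mathcal Y_p}(A_p^\wedge,K(W)_p^\wedge)\\ \downarrow&&\downarrow\\ \mathrm{Map}(A,W)&\longrightarrow&\prod_p\mathrm{Map}(A^\wedge_p,W^\wedge_p)\end{array}$$
is cartesian. Together with (7), this gives $\mathrm{Map}_{\mathcal F}(A,KW)\simeq\mathrm{Map}(A,W)$. So the forgetful functor $\mathcal F\to\mathrm{Sp}^{\ge2}$ has right adjoint $W\mapsto\Sigma^\infty\Omega^\infty W$.

**Conclusion.** This forgetful functor is conservative. It creates totalizations of cosimplicial objects that are split in spectra, because split limits commute with tensor products and completions, and $V$ creates limits. It is therefore comonadic.

Thus $\mathcal S_*^{\ge2}\to\mathcal F$ is a functor between categories comonadic over $\mathrm{Sp}^{\ge2}$, and it commutes with the right adjoints. It is an equivalence by the dual of [HA, 4.7.3.16]. ∎
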